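# Total colouring with Δ+4 colours, and the Total Colouring Conjecture for graphs of large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree Δ has a total colouring with Δ+4 colours. The best previous bound was Δ+10²⁶, for large Δ. We also prove the Total Colouring Conjecture for all graphs whose girth is large in terms of Δ, and we show that cubic graphs of large girth have total chromatic number 4.

## 1. Introduction

A *total colouring* colours the vertices and edges of a graph so that adjacent or incident elements receive different colours. Write χ″ for the least number of colours needed, χ′ for the chromatic index and Δ for the maximum degree. Graphs are finite and simple unless stated otherwise. Clearly χ″ ≥ Δ+1. The Total Colouring Conjecture of Behzad and Vizing asserts that χ″ ≤ Δ+2.

### Previous results

*General graphs.* Molloy and Reed [12] proved χ″ ≤ Δ+10²⁶ for sufficiently large Δ. Hind [7] proved χ″ ≤ χ′+2⌈√χ⌉, where χ is the chromatic number. Small additive constants were known only for special classes:

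- Δ+4 when Δ ≥ |V|/2 (Dalal, McDonald and Shan [4]);
- Δ+3 for 5-colourable graphs (Basavaraju, Chandran, Francis and Naskar [1]);
- Δ+2 for Δ ≤ 5 (completed by Kostochka [11]), and for large graphs with Δ ≥ (|V|−1)/2 (Chen, Folz and Shan [3]).

The preprint [14] claims the full conjecture, but the current literature, including [3], treats it as open.

*Large girth.* Kostochka's theorem on list edge colouring [10] gives χ″ ≤ Δ+3 when the girth is large in terms of Δ. For the *fractional* total chromatic number at large girth, Kaiser, King and Král' [8] obtained the value Δ+1 when Δ = 3 or Δ ≥ 4 is even. Kardoš, Král' and Sereni [9] obtained Δ+1+ε for every Δ.

*Cubic graphs.* Here χ″ is 4 or 5. No example with χ″ = 5 and girth at least 5 is known, and it was open whether any lower bound on the girth forces χ″ = 4. See Brinkmann, Preissmann and Sasaki [2].

### New results

**Theorem 1.** Let G be a loopless multigraph with χ′(G) ≤ k, and let c: V(G) → {1,…,k+3} be any function. Then G has a proper edge colouring with colours 1,…,k+3 in which, for every vertex v, no edge at v has colour c(v).

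Taking c to be a proper vertex colouring gives χ″ ≤ χ′+3. By Vizing's theorem, **every graph satisfies χ″ ≤ Δ+4**. Every graph with χ′ = Δ satisfies χ″ ≤ Δ+3, the bound of the Weak Total Colouring Conjecture [1].

**Theorem 2.** For every Δ there is g such that every graph with maximum degree Δ and girth at least g has χ″ ≤ Δ+2.

**Theorem 3.** There is g such that every graph with maximum degree 3 and girth at least g has χ″ = 4.

We do not prove the bound Δ+2, or even Δ+3, for all graphs. We make no attempt to optimise the girth bounds.

### Method

Kaiser, King and Král' [8] cut an oriented 2-factor at a sparse set of places and start each piece from a random seed. They propagate the seed deterministically along the orientation and repair conflicts by local exchanges. This produces one random total independent set.

In Theorem 3 we use that scheme to produce all colour classes at once. We apply the whole scheme twice, once for each of the two bits of a colour. Theorem 2 combines oriented 2-factors with a random greedy order. The proof of Theorem 1 is deterministic: conflicts are passed along a subgraph in which each vertex has at most one successor. Setting aside some edges and giving them new colours is a standard device, used also in [12].

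## 2. Proof of Theorem 1

Start with a proper edge colouring with colours 1,…,k. We shall uncolour and recolour edges, always keeping the partial colouring proper. Every uncoloured edge is given a direction and called an *arc*. In- and out-degrees refer to arcs.

There are phases i = 1,…,k. After phase i the following will hold.

1. Every vertex has out-degree at most 1 and in-degree at most 2.
2. If c(v) > i, then v has out-degree 0.
3. If c(v) ≤ i, then no edge at v has colour c(v).

These conditions hold initially, with i = 0.

**Phase i.** At the start of the phase, let M be the matching of edges of colour i. Call the arcs present at that moment, with their directions, *old arcs*. The phase changes only edges of M and the edges underlying old arcs.

Treat the vertices u with c(u) = i one at a time. If u has no edge of colour i, do nothing. Otherwise uncolour that edge uw and direct it u→w. Then repeat the following step for as long as the head w of the most recently created arc has in-degree 3.

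> Choose an arc x→w that is currently present and is an old arc, and give it colour i. If x has another edge xy of colour i, uncolour it and direct it x→y.

*The step is possible.* Each of the three arcs entering w is an edge of M, a reversed old arc, or an old arc. At most one is an edge of M, since M is a matching. At most one is a reversed old arc, since at most one old arc leaves w. So at least one is an old arc. The vertex w has just lost its edge of colour i, so the colouring is proper after the step.

*The repetition stops.* Each step removes an old arc, so it suffices to show that no newly created arc is old. The arc u→w is not old, by condition 2 before the phase. The arc x→y is not old, because the only old arc leaving x is the different edge x→w.

*The conditions are restored.* A step returns the in-degree of w to 2 and raises at most one other in-degree, that of the new head y. So all in-degrees are at most 2 when the repetition stops.

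A step never raises an out-degree. The only increase is at u, from 0 to 1. This gives conditions 1 and 2.

Once u has been treated, it never regains colour i. It cannot play the role of x, since no old arc leaves it. It cannot play the role of w, since it has no edge of colour i to lose. Other colours are untouched, so condition 3 holds.

**The last three colours.** After phase k, let K be a component of the graph of uncoloured edges. It has maximum degree at most 3. Its number of edges equals its number of vertices of out-degree 1. Since K is connected, it has at most one cycle and at most one vertex of out-degree 0.

Colour the cycle, if there is one, properly with k+1, k+2, k+3. Extend this greedily outwards from the cycle, or from any vertex if K is a tree. Each new edge meets at most two edges of K that are already coloured, so three colours suffice.

A vertex v of K with c(v) > k has out-degree 0. So there is at most one such vertex, and its degree in K is at most 2. Permute the three colours on K so that c(v) is absent at v. ∎

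## 3. Two tools for large girth

A *k-frame* is a (2k+1)-regular graph whose edges are partitioned into a perfect matching M and oriented 2-factors F₁,…,Fₖ. The free product Λ of k copies of ℤ and one copy of ℤ₂ acts on its vertices, v ↦ vγ, by following these edges. The Cayley graph of Λ is an infinite k-frame T, which is a tree.

**Lemma 4.** Let G have girth at least g ≥ 3, and let M be a matching with Δ(G−M) ≤ 2k. Then G is a subgraph of a finite k-frame of girth at least g whose perfect matching meets G in M. In this frame, every path of length less than g between vertices of G lies in G.

*Proof.* Give each vertex v a set of 2k−d_{G−M}(v) *slots*, and one further matching slot if M misses v. A free product of finitely many copies of ℤ₂ is residually finite. So there is a finite group Q, with an involution s for each slot s, in which every nonempty trivial word of length less than g in these involutions has two equal consecutive letters.

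Take a copy G×{γ} for each γ ∈ Q. For each slot s at v, join (v,γ) to (v,γs).

Consider a cycle, or a path with both ends in one copy, of length less than g. Its new edges spell a trivial word. Two equal consecutive letters would mean that the same edge is traversed twice. So the word is empty.

The copies of M and the edges from matching slots form a perfect matching. The remaining graph is 2k-regular, and splits into 2-factors by Petersen's theorem. ∎

The same construction embeds any graph of maximum degree Δ and girth at least g in a Δ-regular graph of girth at least g.

Now give the vertices of a frame independent, identically distributed labels. A *probe* is a measurable procedure that starts by reading the label of a vertex v. It then repeatedly either reads the label of a neighbour of a vertex already read, or halts and accepts or rejects. It addresses vertices as vγ, and its actions depend only on the labels it has read. Probes are a form of local computation algorithm [15].

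**Lemma 5.** Suppose that finitely many probes have rejection probabilities on T with sum p. Let G be a finite k-frame of girth greater than 2q. Let X ⊆ V(G) have at most s vertices in each ball of radius q, and condition each label in X to lie in a prescribed set of probability at least η. If

$$q^2p\,\eta^{-s}\le 1/4,$$

then with positive probability no probe, started at any vertex of G, rejects within q reads.

*Proof.* For a probe j, a vertex v and a set K ⊆ Λ with |K| ≤ q, let B(j,v,K) be the event that the probe started at v reads exactly the addresses in K and rejects. This event depends only on the labels of vK.

By the girth assumption, its unconditioned probability p_{j,K} is the same as on T. Hence Σ p_{j,K} ≤ p. Conditioning multiplies each probability by at most η^{−s}.

For a vertex x and a given K, at most q vertices v satisfy x ∈ vK. So the events involving x have total probability at most qpη^{−s}. The events sharing a label with any given event therefore have total probability at most 1/4. The Lovász Local Lemma [13] applies with weight 2P(B) for each event B, since the relevant products ∏(1−2P(B)) are at least 1/2. ∎

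**How the lemma is used.** We list properties of a labelling. Each has a probe that evaluates the relevant definitions near its starting vertex and rejects only if it finds the property false. We check two things.

- On T, the properties fail at a given vertex with total probability at most p.
- On G, if the earlier properties hold everywhere, the probe decides the next one within q reads.

Lemma 5 and induction along the list then give a labelling of G for which all the properties hold everywhere. Ties between continuous labels have probability zero and are ignored.

## 4. Proof of Theorem 2

**Proposition 6.** For every k ≥ 1 there is g with the following property. Let G be a finite k-frame of girth at least g. Let Y be a set of vertices at pairwise distance at least g, and let b: Y → {2,3}. Then G−M has a total colouring with colours 1,…,2k+2 such that:

- its vertex colouring is proper on all of G;
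- each y ∈ Y has colour b(y), and all neighbours of y in G have colour 1.

We prove this in §§4.1–4.3.

### 4.1 Colouring the vertices

The label of a vertex consists of a uniform *time* in [0,1] and an independent uniform *preference order* on the 2k+2 colours. Each vertex v takes its most preferred colour c(v) not taken by an earlier neighbour. On T this is almost surely well defined, since there is no infinite path with decreasing times.

For 1 ≤ i ≤ k+1, let Vᵢ be the set of vertices of colour 2i−1 or 2i.

A vertex with a later neighbour has at least two available colours, so it never takes its last preference. This gives the following rule.

> **Forcing.** Suppose that w ranks a first, and that all neighbours of w except one, v, rank a last. Then c(w) = a, unless v is earlier than w and has colour a.

**Lemma 7.** There is δ = δ(k) > 0 with the following property. Let W be a set of neighbours of a vertex v of T, and let C be the component of T−W containing v. For every i and every event E determined by the colours on C,

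$$P(E\text{ and }W\subseteq V_i)\ge\delta\,P(E).$$

*Proof.* By splitting E, we may assume that it specifies c(v) = d. Choose a ∈ {2i−1,2i} with a ≠ d. Replace some preference orders by fixed ones: v ranks d first, the vertices of W rank a first, and their other neighbours rank a last.

If E held before this change, then afterwards W has colour a and the colours on C are unchanged. This follows by induction along the relation "earlier neighbour". The vertices of W get a by forcing. The vertex v gets d, because no earlier neighbour has d. Every other vertex of C has all its neighbours in C.

At most (2k+2)² orders were replaced. They already have the fixed values with probability at least δ = ((2k+2)!)^{−(2k+2)²}, independently of the times and the other orders. ∎

### 4.2 Partitioning the edges

Form a bipartite graph B with vertices v^out and v^in for each v. It has an edge u^out v^in for each arc u→v of F₁,…,Fₖ. Each Fᵢ is a perfect matching of B.

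Put N₀ = ∅. For i = 1,…,k, let Dᵢ be the union of those components of N_{i−1} ∪ Fᵢ that contain some v^out with v ∈ Vᵢ. Define

$$H_i=F_i\,\triangle\,D_i,\qquad N_i=N_{i-1}\,\triangle\,D_i,\qquad H_{k+1}=N_k .$$

By induction, these sets are matchings, and:

- Nᵢ covers v^out exactly when v ∈ V₁ ∪ … ∪ Vᵢ;
- Hᵢ covers v^out exactly when v ∉ Vᵢ.

Indeed, an out-vertex missed by N_{i−1} is the end of an alternating path. That path enters every further out-vertex by an edge of N_{i−1}. So it contains no second out-vertex missed by N_{i−1}, and switching it has the stated effect.

Thus H₁,…,H_{k+1} partition G−M into digraphs with in- and out-degrees at most 1, and the vertices of Vᵢ have out-degree 0 in Hᵢ. Such a partition also follows from Galvin's theorem [5], but we need this explicit one.

Suppose that no Hᵢ contains a directed cycle. Then colour each path of Hᵢ alternately with 2i−1 and 2i, so that its last edge avoids the colour of its last vertex. This gives a total colouring of G−M.

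### 4.3 Excluding cycles

Let r be large and L = r². We require the following at every vertex v, in the order listed and with i increasing.

- **(P1)** No path with r edges starting at v has decreasing times.
- **(P2)** For 1 ≤ i ≤ k, the walk in B from v^in that alternately follows Fᵢ and N_{i−1} takes fewer than L steps along Fᵢ.
- **(P3)** For 1 ≤ i ≤ k+1, the walk from v backwards along Hᵢ takes fewer than L steps.

We estimate the failure probabilities on T. For (P1) the probability is at most (2k+1)^r/(r+1)!.

For the other two, note that paths in B project to paths in T. Also, on each component of F₁ ∪ … ∪ Fⱼ in B, the sets Nⱼ and Hⱼ depend only on the colours of the vertices represented in that component.

*(P2).* Suppose that the walk takes a step u^in w^out along Fᵢ. This event is determined by the colours on u's side of the edge uw in T. By Lemma 7, with conditional probability at least δ we have w ∈ V_{k+1}. Then N_{i−1} misses w^out and the walk stops. So the failure probability for each i is at most (1−δ)^{L−1}.

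*(P3).* Suppose that the walk reaches u, and let W be the set of in-neighbours of u in F₁,…,Fₖ. The components of B containing the arcs already traversed contain no arc entering u, since a path in B cannot pass from u^out to u^in. So the event is determined by the colours on the component of T−W containing u. With conditional probability at least δ, we have W ⊆ Vᵢ.

In that case Hᵢ misses u^in. To see this, observe inductively for j < i that the Fⱼ-edge at u^in is a whole component of N_{j−1} ∪ Fⱼ and is not switched. Hence N_{i−1} misses u^in, which settles the case i = k+1. If i ≤ k, the Fᵢ-edge at u^in is again a whole component, and it is switched. So the failure probability for each i is again at most (1−δ)^{L−1}.

For fixed k, the total failure probability is therefore p = e^{−Ω(r log r)}.

Now we count reads on G. If (P1) holds everywhere, each colour is determined by a ball of radius r. If (P2) holds everywhere for i, each component of N_{i−1} ∪ Fᵢ has at most 2L vertices. Recursively, the Nᵢ-edge or Hᵢ-edge at a vertex is found from O(Lⁱ) colours. So q = e^{O(r)} reads suffice for every probe, and q²p → 0.

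Finally, prescribe the preference orders within distance 2 of Y. Each y ranks b(y) first, its neighbours rank 1 first, and the vertices at distance 2 rank 1 last. By forcing and induction on time, y gets b(y) and its neighbours get 1.

Take g > 2q+4. In Lemma 5 we may then use s = (2k+2)² and η = 1/(2k+2)!, which do not depend on r. For large r the lemma gives (P3) everywhere, so no Hᵢ has a cycle. This proves Proposition 6. ∎

### 4.4 Deducing Theorem 2

The case Δ ≤ 1 is trivial. If Δ = 2k, apply Lemma 4 with M = ∅ and Proposition 6 with Y = ∅.

Let Δ = 2k+1, and let g be given by Proposition 6. We may assume that G is Δ-regular, with girth at least 2(Δ+1)^{g+2}. A perfect matching in the bipartite double cover of G yields a spanning subgraph of G consisting of disjoint edges and cycles. After splitting the even cycles into edges, all its cycles are odd.

Haxell's theorem [6] says that a graph of maximum degree at most d, with its vertices partitioned into sets of size at least 2d, has an independent transversal. Apply it to the vertex sets of these cycles, joining vertices at distance at most g+2 in G. We obtain one vertex from each cycle, with pairwise distances greater than g+2. All other vertices of G are covered by a matching M.

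For each chosen vertex u, delete one edge uu′. The resulting graph G′ has Δ(G′−M) ≤ 2k. The set Y of ends of deleted edges has pairwise distances at least g in G′, and hence in the frame given by Lemma 4.

Apply Proposition 6 with b(u) = 2 and b(u′) = 3, and give M the colour 2k+3. No edge of G′ at u or u′ has colour 1, because its other end has colour 1. So each deleted edge can take colour 1. We have used Δ+2 colours. ∎

## 5. Proof of Theorem 3

Total 4-colourings can be joined across a bridge. Each end has a free colour on its own side. Permute the colours on one side so that the free colours agree and the two ends differ.

So we may assume that G is connected and bridgeless. If G is not cubic, join two copies of G by edges between corresponding vertices of degree 2. This gives a cubic graph with at most one bridge. By Petersen's theorem, a connected cubic graph with at most two bridges has a perfect matching. In either case, G has a matching covering all its vertices of degree 3.

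By Lemma 4, it suffices to colour 1-frames of large girth.

### 5.1 Propagation rules

Write v⁻ and v⁺ for the predecessor and successor of v on the 2-factor, v* for its mate in M, and e_v for the arc vv⁺. The pair [v] = {v,v*} is a *gate*. We call [v] a *parent* of [v⁺], and [v⁺] a *child* of [v]. Each gate has two parents and two children.

The vertices and arcs are called *signals*. The signals v and e_v are *outputs* of [v] and *inputs* of [v⁺].

A colour is a pair (class, bit) in ℤ₂². For a colour a, let a′ be the other colour of the same class.

Given a function x from gates to ℤ₂, call v *straight* if x[v⁺] = x[v], and *turning* otherwise. Suppose that each gate contains a turning vertex. A gate is *ordinary* if it contains one, and *special* if it contains two.

Give e_v the class x[v⁺], and give v the other class. Define a map π from the outputs of each gate to its inputs:

- if v is straight, π(v) = v⁻ and π(e_v) = e_{v⁻};
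- if v is turning, π(v) = e_{v⁻};
- if v is turning and v* is straight, π(e_v) = (v*)⁻.

Thus π is undefined only on the output arcs of special gates, and it preserves classes. We seek bits y(z) for the signals such that:

- **(A)** y(z) ≠ y(πz) whenever πz is defined;
- **(B)** at each special gate, the two input arcs have different bits and the two output arcs have equal bits.

Given such bits, give the matching edge of each gate the colour a′, where a is the colour of an arc leaving a turning vertex of that gate.

This is a total colouring. At an ordinary gate, let a and b be the colours of the input arcs, and let d be the colour of the predecessor of the straight vertex. Then a and b lie in one class and d in the other, and the colours are:

| | arc in | vertex | matching edge | arc out |
|---|---|---|---|---|
| turning vertex | a | a′ | d | d′ |
| straight vertex | b | d′ | d | b′ |

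Each row has four different colours. The turning vertex differs in class from its mate and from its predecessor. The straight vertex differs from its predecessor since d′ ≠ d. At a special gate both rows have the first form, and (B) makes the two vertices differ.

Condition (A) may be inconsistent around a cycle of π. The following local repair lets us violate it.

Call v a *switch* if v, w₁ = (v*)⁻ and w₂ = v⁻ are straight, while d₁ = w₁⁻ and d₂ = w₂⁻ are turning. Its five *controls* are the vertices d₁ and d₂, the arc f entering w₁, and the arcs a₁ and a₂ entering the mates of w₁ and w₂. Consider the condition

$$y(a_1)\ne y(f)=y(a_2)=y(e_v),\qquad y(d_1)=y(d_2). \tag{S}$$

**Lemma 8.** Suppose that (B) holds, and that (A) fails only at arcs z = e_v for which v is a switch satisfying (S). Then G has a total 4-colouring.

*Proof.* Colour as above. The only conflicts are between the arcs entering and leaving a switch v at which (A) fails.

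The gates [w₁] and [w₂] contain no switch, since their straight vertices follow turning vertices. So (A) holds at their outputs. Name the colours so that the classes are {1,2} and {3,4}, the arc e_v has colour 1, and d₁ and d₂ have colour 3. By (S), the colours are as follows. Change them as the arrows indicate.

| | arc in | vertex | matching edge | arc out |
|---|---|---|---|---|
| w₁ | 1 | 4→2 | 3 | 2→4 |
| w₂ | 2 | 4→1 | 3 | 1→4 |
| v* | 2→4 | 1 | 4→2 | 3 |
| v | 1→4 | 3 | 4→2 | 1 |

Each row now has four different colours. The predecessor, mate and successor of w₁ have colours 3, 1, 1, and those of w₂ have colours 3, 2, 3. So the conflict is removed and none is created.

All these repairs can be made together. The paths w₁v*vw₂ of different switches are disjoint, because [v] contains exactly one switch, [wᵢ] contains none, and wᵢ determines [v]. No two recoloured vertices are adjacent, because each is straight and has a turning predecessor and a turning mate. ∎

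### 5.2 Cuts and seeds

The *link* of a gate is an auxiliary edge joining its two children. The links form a 2-regular graph on the gates, whose components we call *strands*. A gate is ordinary exactly when x differs at the ends of its link.

Let n be large and R = n⁴. Give each link a uniform number in [0,1), each gate a uniform number and a uniform bit, and each signal a uniform bit called its *seed*. All are independent. Vertex labels can supply them: for a gate or its link, add values stored at its two vertices, modulo 1 or 2.

**Provisional classes.** A link is *marked* if its number exceeds those of the R nearest links on each side. Marks are more than R apart, and they cut the strands into segments. On each segment let x₀ alternate, with the gate of largest number receiving its own bit.

A gate is *exposed* if it is among the first n gates on either side of a marked link. This has probability ε = 2n/(2R+1), so n⁻³/2 ≤ ε ≤ n⁻³.

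**Targets.** A signal is *fresh* if it is an input or output of an exposed gate. A signal z that is not fresh is an output of a gate that is ordinary for x₀, so x₀ defines πz. Define the *target* τ(z) to be the seed of z if z is fresh, and τ(πz)+1 otherwise.

A signal z is *settled* if none of z, πz, …, π^{4n}z is fresh. A switch v for x₀ is *active* if:

- the six gates [v⁺], [v], [w₁], [w₂], [d₁], [d₂] are unexposed;
- its five controls are settled;
- (S) holds with τ in place of y.

**Final classes.** Let h₁,…,hₙ be the first n gates on one side of a marked link. The links hⱼh_{j+1} with 1 ≤ j < n, on both sides, are its *candidates*. Suppose that the candidate hⱼh_{j+1} is the link of the gate h. It is *good* if x₀(h) ≠ x₀(h_{j+1}) and the two input arcs of h are settled and have different targets. In particular, h is then unexposed.

At each marked link whose ends have equal x₀, choose the good candidate hⱼh_{j+1} of largest number and change the values at h₁,…,hⱼ. Call the resulting function x.

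The only links with equal values of x at their ends are the chosen candidates, and the gates whose links they are become special. All other gates are ordinary. Passing from x₀ to x leaves π unchanged on signals that are not fresh, and active switches remain switches.

Put N = n(4n+2). We require the following properties, which also make the definitions above meaningful.

- **(Q1)** Among any 4Rn consecutive links, one is marked.
- **(Q2)** From any signal, iterating π reaches a fresh signal within n⁵ steps.
- **(Q3)** If z is settled, one of z, πz, …, π^{4n}z is the arc e_v of an active switch v.
- **(Q4)** Every marked link has a good candidate.
- **(Q5)** For each signal z, the sequence z, πz, …, π^N z defined by x either breaks off or contains a settled signal.

**These properties give a colouring.** Set y(e_v) = τ(e_v) at every active switch v. Set y(z) = 0 where πz is undefined. Otherwise set y(z) = y(πz)+1. This recursion terminates by (Q5) and (Q3).

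If z is settled, then y and τ obey the same recursion from z up to the first arc of an active switch. So y(z) = τ(z). Hence (S) holds at every active switch, and (B) holds at every special gate. Lemma 8 applies.

### 5.3 Obtaining the properties

Each property is checked by a bounded number of probes per vertex. Given (Q1), finding x₀ and the exposure of a gate takes O(n⁵) reads. Given (Q2), finding a target takes O(n⁵) such evaluations. Checking (Q3) or (Q4), or finding a value of x, needs O(n) targets. Checking (Q5) needs O(n²) values of x.

So we may take q = n^{O(1)}. By Lemma 5 with X = ∅, it remains to show that each property fails at a given place in T with probability e^{−Ω(n)}.

**Independence.** The *datum* of a gate consists of x₀, its exposure, and the seeds of its four inputs. These components are independent, and x₀ is uniform. The datum depends only on randomness belonging to the gate's strand, where a seed belongs to the gate of which it is an input. Different strands are independent.

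The *cone* of a gate consists of that gate and its ancestors. The gates of T form a tree. The path between two gates on one strand begins, from either end, with a step to a parent. This has two consequences.

- The gates of a cone lie on different strands, so their data are independent.
- The cones of the gates whose links lie on a strand Σ use disjoint sets of strands, none containing Σ.

Thus a walk that moves from gates to parents, choosing each step from data already seen, meets an independent datum at every step.

In particular, fix the datum of an unexposed gate and let z be one of its inputs. Then z is settled with probability at least 1−(4n+1)ε. Given that it is settled, τ(z) is uniform. Whether it is settled, and its target if so, depend only on the cone of the gate that outputs z.

**(Q1).** The largest number in a window of 4R links lies in the middle 2R with probability 1/2, and that link is then marked. So n disjoint windows give failure probability at most 2⁻ⁿ.

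**(Q2).** Each successive gate is exposed with probability ε. The failure probability is at most (1−ε)^{n⁵} ≤ e^{−n²/2}.

**(Q3).** Write zⱼ = πʲz, and let zⱼ be an input of hⱼ and an output of h_{j+1}. We may assume that h₀ is unexposed. Fix θ ∈ ℤ₂. If z is settled and τ(z) = θ, then τ(z_{4m+1}) = θ+1 for 0 ≤ m < n.

Make n trials, stopping if the sequence reaches a fresh signal. Trial m *succeeds* if z_{4m+1} = e_v for a switch v that meets the definition of active, with θ+1 in place of τ(e_v). At the start of the trial we know z_{4m} and have examined nothing in the cone of h_{4m+1}.

One of the two values of x₀(h_{4m+1}) makes z_{4m+1} an arc e_v. Five further values of x₀ make v a switch. These six values are right with probability 2⁻⁶.

The five gates [v], [w₁], [w₂], [d₁], [d₂] have six parents outside this set, with disjoint cones. If v is a switch, the six signals

$$a_1,\quad a_2,\quad \pi f=(d_1^*)^-,\quad \pi d_1=e_{d_1^-},\quad \pi d_2=e_{d_2^-},\quad z_{4m+4}=(d_2^*)^-$$

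are outputs of these six parents, one each. So the controls are examined in five disjoint cones, and the cone needed for the next trial is untouched.

For large n, the six gates in the definition of active are unexposed and all controls are settled with conditional probability at least 1−(6+5(4n+1))ε ≥ 1/2. The five targets are then independent and uniform, so they satisfy the four equations in (S) with probability 2⁻⁴.

Each trial therefore succeeds with conditional probability at least 2⁻¹¹. Summing over θ, property (Q3) fails with probability at most 2(1−2⁻¹¹)ⁿ.

**(Q4).** Condition on the strand of the marked link. Its 2(n−1) candidates are good independently, each with probability at least (1−(8n+3)ε)/4 ≥ 1/8. The failure probability is at most (7/8)^{2n−2}.

**(Q5).** Here x may depend on gates further up the sequence, so we bound all possibilities at once. The probe never rejects if it needs a value of x that is undefined.

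Use zⱼ and hⱼ as before. If (Q5) fails, every 4n+1 consecutive signals in the sequence include a fresh one. Hence at least n of h₀,…,h_{N−1} are exposed.

At a signal that is not fresh, x₀ determines the next signal. At a fresh signal there are at most four possibilities. At most 2n fresh signals occur before the n-th exposed gate. So that part of the sequence is described by x₀, the exposures, and a word in {1,2,3,4}^{2n}.

For a fixed word, the resulting walk meets independent data. It therefore meets n exposed gates among its first N with probability at most (Nε)ⁿ. The failure probability is at most (16Nε)ⁿ ≤ (96/n)ⁿ.

Thus q²p → 0 as n → ∞. Fix n so that q²p ≤ 1/4. Every 1-frame of sufficiently large girth then has a labelling satisfying (Q1)–(Q5), and hence a total 4-colouring. ∎
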